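\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\St}[2]{\medskip\noindent{\bf #1:} {\em #2}\medskip}
\newcommand{\Pf}{\noindent{\em Proof:} }

\begin{document}

\begin{center}
{\Large\bf Scattering data, hydrodynamic fluctuations\\ and the Calogero-Sutherland model}\\[2mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the quantum Calogero-Sutherland (CS) gas with the short range potential $g(g-1)/4\sinh^2(x/2)$, at positive density and on the Euler scale. The particle density is shown to be given, in operator norm, by an explicit variational formula in the scattering data. From this we derive generalized hydrodynamics from the Schr\"odinger equation, for all $g>0$ and all macroscopic times, without assuming local equilibrium. For $g\geq1$ we show that the formula remains accurate below the size of thermal fluctuations, and we prove that these fluctuations follow the linearised hydrodynamic equation. For ideal gases of quasi-particles this yields a multi-time central limit theorem with an explicit covariance.
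\end{abstract}

\section{Introduction}

Carey and Langmann \cite{CL} realised the CS model as a quantum field theory of anyons. There the coupling $g=\nu^2$ enters through a constant exchange phase, and the particle momenta are shifted momenta of free fermions. They proposed their Hamiltonian as a starting point for anyon models with interactions. One of the main things wanted from such a field theory is a description of how a macroscopic amount of gas moves and fluctuates. This is also the aim of the collective field approach \cite{AW}.

The problem becomes hard when the exchange phase depends on the momenta, because particles then displace each other in collisions. This happens in the CS model with imaginary period, whose potential has short range \cite{Su}. For such systems, generalized hydrodynamics (GHD) \cite{CDY,BCDF,Sp} makes two predictions. The local distribution of rapidities should obey a nonlinear transport equation, and its fluctuations should be carried by the linearised equation \cite{DS,DPSY}.

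The first prediction is a theorem for some classical systems, among them hard rods \cite{BDS} and the box-ball system \cite{CrS}. Building on \cite{Ag}, Aggarwal and Nicoletti recently proved the hydrodynamic limit \cite{AN1} and a fluctuation theorem \cite{AN2} for the classical Toda lattice. On the quantum side, Bulchandani and Essler \cite{BE} found an exact transport equation for the rational Calogero model (see also \cite{Sa}), where the equation is free streaming. Doyon and H\"ubner \cite{DH} proposed a route to GHD through Bethe wave packets. We know of no published proof of either prediction for a quantum gas with a non-trivial scattering shift.

We address both predictions for the short range CS gas. The main tool is a comparison, valid for all states, between the positions of the particles and a classical function of their scattering data. It starts from the duality between the CS and Ruijsenaars systems \cite{Ru,DE}, which writes a product over particles as a sum of exponentials. Keeping the largest term of such a sum is the idea of Lax and Levermore \cite{LL}, and the outcome is a quantum analogue of the asymptotic scattering relation of \cite{Ag}. The difficulty here is that the $2^N$ terms do not commute. We also construct positive conserved densities which are monotone under a discrete flow. These connect the scattering data with the local state of the gas. Our treatment of the limiting equation uses the change of variables of \cite{DSY} and the fixed point equation of \cite{HD}.

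We do not treat external forces, nor the fluctuations of order one at zero entropy. In the fluctuation theorem the initial fluctuations are specified through the scattering data. We verify that hypothesis for ideal gases of quasi-particles, but not for Gibbs states in a box or trap.

\section{Summary}

We describe the results here and leave some definitions to later sections. For $g>0$ the Hamiltonian is
\begin{equation}\label{H}
H=-\frac12\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+\sum_{i<j}\frac{g(g-1)}{4\sinh^2(x_{ij}/2)},\qquad x_{ij}=x_i-x_j,
\end{equation}
with wave functions behaving like $|x_{ij}|^g$ at collisions. Thus $2H$ is the Hamiltonian of \cite{CL} with circumference $2\pi i$. Write
\begin{equation}\label{theta}
\frac{\Gamma(g+ik)}{\Gamma(1+ik)}=r(k)e^{i\theta(k)},\qquad r>0,\quad\theta(0)=0,\qquad\varphi=2\theta'.
\end{equation}
The two-body phase $2\theta(k)$ tends to the anyon value $\pm\pi(g-1)$ as $k\to\pm\infty$, and $\varphi$ is the scattering shift. Particle numbers, lengths and times will all be of order $L$, with $L\to\infty$.

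The GHD equation for the density $\rho(t,x,p)$ of particles with rapidity $p$ is
\begin{equation}\label{GHD}
\partial_t\rho+\partial_xj=0,\qquad j\,(1-\varphi*\rho)=\rho\,(p-\varphi*j),
\end{equation}
where $*$ is convolution in $p$. With $j=v^{\rm eff}\rho$, the second relation is the usual equation for the effective velocity. We call $\rho(x,p)$ {\em admissible} if
\[
0\leq2\pi\rho\leq1-\varphi*\rho,\qquad\iint(1+|x|+p^2)\rho\,dx\,dp<\infty ,
\]
and we associate with it the coordinate
\begin{equation}\label{Ups}
\Upsilon(x,p)=x+\frac12\int\sgn(x'-x)\,(\varphi*\rho)(x',p)\,dx'.
\end{equation}
The map $(x,p)\mapsto(\Upsilon(x,p),p)$ sends $\rho$ to a density $n(y,p)/2\pi$ with $0\leq n\leq1$, and it turns Eq.~\eqref{GHD} into free streaming (Propositions 3 and 4).

Let $P_j$ be the rapidities and $Y_j$ the conjugate positions. We use the exact identity
\[
\prod_j(1+e^{x_j-La})=\sum_{I\subset\{1,\dots,N\}}e^{Z_I},\qquad
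Z_I=\sum_{j\in I}(Y_j-La)+\frac12\sum_{i\in I,\,j\notin I}\varphi(P_i-P_j).
\]
The logarithm of the left side is of order $L^2$. Theorem 1 says that it equals $\max_IZ_I$, evaluated on the outcome of a joint measurement of the $Y_j$ and $P_j$, up to $O(L^{3/2})$ in operator norm. The same theorem gives upper and lower bounds which are accurate to $O(L^{4/3})$.

In Section 5 we construct positive densities for the conserved quantities
\[
\sum_j\kappa_u(P_j),\qquad\kappa_u(p)=\frac{g}{(u-p)^2+g^2/4},\qquad u\in\R,
\]
which together determine the rapidities. If these densities obey a law of large numbers at time $0$, then they do so at time $Lt$, and the limit is given by the solution $\rho_t$ of Eq.~\eqref{GHD} (Theorem 2).

Finally, let $x_j(s)=e^{isH}x_je^{-isH}$, and consider the fluctuation field
\begin{equation}\label{X}
X_{t,a}=L^{-1/2}\Big(\sum_j\big(x_j(Lt)/L-a\big)_+-L\iint(x-a)_+\,\rho_t\,dx\,dp\Big).
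\end{equation}
Its second derivative in $a$ is the density fluctuation. Theorem 3 shows that, for $g\geq 1$, $X_{t,a}$ is asymptotically the initial fluctuation of the scattering data tested against
\begin{equation}\label{zeta}
\zeta_{t,a}(y,p)=\big(y+tp-\Upsilon_t(a,p)\big)_++\frac12\int_a^\infty(\varphi*\rho_t)(x,p)\,dx ,
\end{equation}
where $\Upsilon_t$ belongs to $\rho_t$. For ideal gases of quasi-particles the limit is Gaussian, with covariance
\begin{equation}\label{cov}
\frac1{2\pi}\iint n(1-n)\,\zeta_{t,a}\,\zeta_{t',a'}\,dy\,dp
\end{equation}
(Theorem 4).

\section{Preliminaries}

\subsection{Notation}
We fix $g>0$ and $\Lambda>0$, and always assume $N\leq\Lambda L$ and $L\geq1$. Constants $C$ may depend on $g$, $\Lambda$ and on bounds for the parameters $t,\tau$ below. They never depend on $L$, $N$, $a$ or the subset $I$. We write $e_I$ for the indicator vector of $I$, and $y_I=\sum_{j\in I}y_j$.

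The integral formula for $\Gamma'/\Gamma$ gives
\begin{equation}\label{phihat}
\varphi(k)=\int_\R\hat\varphi(s)e^{-iks}ds,\qquad\hat\varphi(s)=\frac{e^{-|s|}-e^{-g|s|}}{1-e^{-|s|}}.
\end{equation}
Hence $\varphi$ is even and $O(k^{-2})$. With $d=\frac14\min(1,g)$, it is holomorphic and bounded, together with its derivatives, for $|{\rm Im}\,k|\leq2d$.

Let $\delta(x)=\prod_{i<j}|2\sinh(x_{ij}/2)|^{2g}$, and let $\cH_N$ be the space of symmetric functions in $L^2(\R^N,\delta\,dx)$. Multiplication by $\delta^{1/2}$ leads back to the form \eqref{H}. A {\em state} is a unit vector in $\bigoplus_{N\leq\Lambda L}\cH_N$ tensored with an auxiliary Hilbert space, so mixed states are included. All our operators conserve $N$, and we suppress the auxiliary space.

\subsection{The hypergeometric Fourier transform}
Let $s_{jk}$ be the transpositions and $s_j=s_{j,j+1}$. Put
\[
D_j=\partial_j+\frac g2\sum_{k\neq j}\coth\frac{x_{jk}}2\,(1-s_{jk}),\qquad
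T_j=D_j-\frac g2\sum_{k>j}s_{jk}+\frac g2\sum_{k<j}s_{jk}.
\]
These operators preserve $C_c^\infty(\R^N)$, and the $D_j$ are skew-symmetric. The Cherednik operators $T_j$ commute. They obey $s_jT_j-T_{j+1}s_j=-g$, and $s_j$ commutes with the other $T_k$. Symmetric polynomials in the $T_j$ commute with permutations, and $H=-\frac12\sum T_j^2$.

Let $\Phi_\lambda(x)$ be the Heckman-Opdam function, normalised by $\Phi_\lambda(0)=1$, and let $\tilde\psi(p)=\int\psi\,\Phi_{-ip}\,\delta\,dx$. We use four known results. The first three are the Plancherel and Paley-Wiener theorems of \cite{Op} (see also \cite{Sch}) for the root system $A_{N-1}$, combined with the Fourier transform in the centre of mass. The fourth is the minuscule case of \cite[Theorem 1]{DE}.

\begin{itemize}
\item[(F1)] For a suitable constant $c_N$, the map $\psi\mapsto\hat\psi=c_N\tilde\psi\prod_{i<j}p_{ij}r(p_{ij})$ is unitary from $\cH_N$ onto the antisymmetric functions in $L^2(\R^N,dp)$.
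\item[(F2)] If $\eta\in C_c^\infty$ is symmetric, then $\tilde\eta$ is entire, and for every $k$ the function $(1+|p|)^k|\tilde\eta(p)|\exp(-\max_{x\in{\rm supp}\,\eta}x\cdot{\rm Im}\,p)$ is bounded.
\item[(F3)] Bounded symmetric functions $m(p)$ act as a $*$-algebra of multipliers on the whole of $L^2(\R^N,\delta\,dx)$, with norm at most $\sup|m|$. They commute with permutations and extend the multipliers of (F1). A symmetric polynomial $m(ip)$ acts on $C_c^\infty$ as $m(T)$. If $m(p)=\int e^{-i\xi\cdot p}dk(\xi)$, with $k$ a finite symmetric complex measure on a cube $B=[R_1,R_2]^N$, then $m$ preserves $C_c^\infty$. Moreover ${\rm supp}\,m\eta\subset K_\eta+B$, where the compact set $K_\eta$ depends only on $\eta$.
\item[(F4)] For $0\leq k\leq N$,
\[
\sum_{|I|=k}e^{x_I}\,\Phi_\lambda(x)=\sum_{|I|=k}\ \prod_{i\in I,\,j\notin I}\frac{\lambda_{ij}+g}{\lambda_{ij}}\;\Phi_{\lambda+e_I}(x).
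\]
\end{itemize}
We identify $\psi$ with $\hat\psi$ whenever convenient. On $L^2(\R^N,dp)$ let $P_j=p_j$ and $Y_j=i\partial/\partial p_j$. Then $H=\frac12\sum P_j^2$, which fixes the self-adjoint realisation, and $\sum x_j=\sum Y_j$.

\subsection{Measuring the scattering data}
Let $\gamma_\sigma$ be the square root of the centred normal density with variance $\sigma^2$. On $L^2(\R^N,dp)$ define
\begin{align*}
(E\chi)(y',p')&=\prod_j\gamma_{L^{-1/3}}(P_j-p_j')\,\gamma_{L^{2/3}}(Y_j-y_j')\;\chi\ \in L^2(\R^N),\\
(W\chi)(y,p)&=(2\pi)^{-N/2}\int\chi(k)\,e^{iy\cdot k}\prod_j\gamma_{L^{-1/2}}(k_j-p_j)\,dk .
\end{align*}
Both maps are isometries. The first is a coarse measurement and the second is the coherent state transform. Their composition $V=WE$ maps into $L^2(\R^{4N})$. It is the $N$-th tensor power of a one-particle isometry $V_1$, and likewise $W$ is the tensor power of $W_1$.

The {\em sample} of a state $\psi$ is the random family $(y_j,p_j,y_j',p_j')_{j\leq N}$ with density $|V\psi|^2$. Its empirical measure is
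\[
\mu_L=L^{-1}\sum_j\delta_{(y_j/L,\,p_j)} .
\]

We need two elementary facts. By Plancherel's theorem in $(y',p')$, for any closed operator $S$ on $L^2(\R^N)$,
\begin{equation}\label{kick}
\|SE\chi\|^2=\E\,\|S\,e^{is'\cdot P}e^{is\cdot Y}\chi\|^2 .
\end{equation}
Here the $s_j,s_j'$ are independent centred normal variables with standard deviations $\frac12L^{-2/3}$ and $\frac12L^{1/3}$. Secondly, their characteristic functions show that, in every state, $(y_j-y_j')/L$ and $p_j-p_j'$ are centred normal variables with variances $O(L^{-2/3})$. Similarly $p_j$ has the law of $P_j$ plus an independent centred normal variable with variance $O(1/L)$.

\section{Positions from scattering data}

\subsection{An exact relation}
Let $v(p)=tp+\tau\kappa_u(p)$ and $U_v=\exp(-iL\sum_j\int_0^{P_j}v)$. For $\tau=0$ this is $e^{-iLtH}$. Define
\[
G=G_a^v=U_v^*\sum_j\log(1+e^{x_j-La})\,U_v ,
\]
and, on $L^2(\R^N,dp)$,
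\[
Z_I=Y_I+\Theta_I(P),\qquad\Theta_I(p)=L\sum_{j\in I}(v(p_j)-a)+\frac12\sum_{i\in I,\,j\notin I}\varphi(p_{ij}).
\]
More precisely, $Z_I$ is the self-adjoint operator $e^{i\vartheta}Y_Ie^{-i\vartheta}$, where
\[
\vartheta=L\sum_{j\in I}\int_0^{p_j}(v-a)+\sum_{i\in I,\,j\notin I}\theta(p_{ij}).
\]

\St{Proposition 1}{Let $U_v\eta\in C_c^\infty$ be symmetric. Then
\begin{align}
(e^G\eta)^\wedge&=\sum_Ie^{Z_I}\hat\eta,\label{E1}\\
\|e^{\alpha Z_I}\hat\eta\|&\leq\|e^{\alpha G}\eta\|\qquad(\alpha\geq0),\label{E2}\\
\sum_I\|e^{\alpha Z_I}\hat\eta\|^2&\leq\|e^{\alpha G}\eta\|^2\qquad(\alpha\geq\tfrac12).\label{E3}
\end{align}}

The proof is in Appendix A.

\subsection{The classical approximation}
Let $z_I=y_I+\Theta_I(p)$, a function of the sample. Put
\[
z_*=\max_Iz_I,\qquad z_{(\alpha)}=\frac1{2\alpha}\log\sum_Ie^{2\alpha z_I}.
\]
A {\em marking} is a measurable choice of a subset $J=J(y',p')$ which depends only on the coarse outcomes. It defines a function $z_J$, and $z_J\leq z_*\leq z_{(\alpha)}$. Set $\alpha_0=dL^{-1/3}$.

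\St{Theorem 1}{For all $g>0$,
\begin{equation}\label{norm}
\|VG-z_*V\|\leq CL^{3/2}.
\end{equation}
Moreover, for $0<\alpha\leq\alpha_0$ and every marking $J$,
\begin{equation}\label{sharp}
\|e^{-\alpha z_{(\alpha)}}Ve^{\alpha G}\|\leq M_\alpha,\qquad\|e^{\alpha z_J}Ve^{-\alpha G}\|\leq M_\alpha,
\end{equation}
where $M_\alpha=\exp(C\alpha^2L^2+C\alpha L^{4/3})$.}

The bounds \eqref{sharp} contain no factor $2^N$, and this is what gives access to the fluctuations. We need the following lemma, also proved in Appendix A.

\St{Lemma 1}{For $|\alpha|\leq\alpha_0$ and $\chi$ in the domain of $e^{\alpha Z_I}$,
\[
\|e^{\alpha z_I}W\chi\|\leq e^{C\alpha^2L^2+C|\alpha|L}\|e^{\alpha Z_I}\chi\|,\qquad
\|e^{\alpha Z_I}E\chi\|\leq e^{C|\alpha|L^{4/3}}\|e^{\alpha Z_I}\chi\|.
\]}

\noindent{\em Proof of Theorem 1:} It suffices to work with vectors $\psi$ such that $U_v\psi\in C_c^\infty$, since these form a core for every $e^{\alpha G}$. Put $\eta=e^{-G}\psi$ and $\chi_I=e^{Z_I}\hat\eta$. By Eq.~\eqref{E1}, $V\psi=\sum_IV\chi_I$. We apply the Cauchy-Schwarz inequality pointwise, then Lemma 1, then Eq.~\eqref{E3}:
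\[
\|e^{-\alpha z_{(\alpha)}}V\psi\|^2\leq\sum_I\|e^{-\alpha z_I}V\chi_I\|^2\leq M_\alpha^2\sum_I\|e^{(1-\alpha)Z_I}\hat\eta\|^2\leq M_\alpha^2\|e^{-\alpha G}\psi\|^2 .
\]
This is the first bound in Eq.~\eqref{sharp}.

Let $Z_J$ act as $Z_{J(y',p')}$ on the fibre over $(y',p')$. By Lemma 1 and Eq.~\eqref{E2},
\[
\|e^{\alpha_0Z_J}E\psi\|^2\leq\sum_I\|e^{\alpha_0Z_I}E\psi\|^2\leq2^Ne^{C\alpha_0L^{4/3}}\|e^{\alpha_0G}\psi\|^2 .
\]
Here $2^N\leq e^{C\alpha_0L^{4/3}}$. Since $E$ is an isometry, the three lines theorem gives $\|e^{\alpha Z_J}Ee^{-\alpha G}\|\leq e^{C\alpha L^{4/3}}$. Applying the first part of Lemma 1 in each fibre proves the second bound.

Now take $\alpha=dL^{-1/2}$, so that $M_\alpha\leq e^{CL}$. Lemma 1 and Eq.~\eqref{E2}, summed over $I$, give $\|e^{\alpha z_*}Ve^{-\alpha G}\|\leq2^{N/2}M_\alpha$. Since $e^{\alpha z_{(\alpha)}}\leq2^{N/2}e^{\alpha z_*}$, the first bound in Eq.~\eqref{sharp} gives the same estimate with $-\alpha$ in place of $\alpha$. By the three lines theorem, the holomorphic family $e^{sz_*}Ve^{-sG}$ has norm at most $\exp(CL^{3/2}|{\rm Re}\,s|)$ for $|{\rm Re}\,s|\leq\alpha$. Cauchy's estimate on the circle $|s|=dL^{-3/2}$ bounds its derivative at $0$, which is Eq.~\eqref{norm}. \QED

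\subsection*{Appendix A. Proofs}

\noindent{\bf A.1 Proof of Proposition 1:} Conjugating with $U_v$ and translating, we may assume $v=0$ and $a=0$. Define
\[
c_I(p)=\prod_{i\in I,\,j\notin I}\frac{\Gamma(g-ip_{ij})}{\Gamma(-ip_{ij})}.
\]
By Eq.~\eqref{theta}, $\chi:=e^{-i\vartheta}\hat\eta$ is a constant times $c_I\,\tilde\eta\,n_I$. Here $n_I$ is the product of the factors $p_{ij}r(p_{ij})$ over the pairs $i<j$ inside $I$ or inside its complement. The function $n_I$ is invariant under translations along $e_I$. The function $s\mapsto c_I(p+se_I)$ is holomorphic and polynomially bounded for ${\rm Im}\,s\geq0$. By (F2), $\chi$ is therefore in the domain of $e^{\alpha Y_I}$ for all $\alpha\geq0$, and $(e^{\alpha Y_I}\chi)(p)=\chi(p+i\alpha e_I)$. Since
\[
c_I(p+ie_I)=c_I(p)\prod_{i\in I,\,j\notin I}\frac{g-ip_{ij}}{-ip_{ij}},
\]
summing (F4) over $k$ gives Eq.~\eqref{E1}.

Suppose that $\eta$ is supported in $\{G\leq b\}$. As $x_I\leq G$, (F2) bounds $\|e^{\alpha Y_I}\chi\|$ by $e^{\alpha b}$ times a polynomial in $\alpha$. Letting $\alpha\to\infty$ shows that
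\begin{equation}\label{supp}
\one(Z_I>b)\hat\eta=0 .
\end{equation}
By approximation this holds for every $\eta\in\cH_N$ supported in $\{G\leq b\}$. For general $\eta$ it follows that $\|\one(Z_I>b)\hat\eta\|\leq\|\one(G>b)\eta\|$. Integrating the square of this inequality against $2\alpha e^{2\alpha b}db$ gives Eq.~\eqref{E2}.

By Eq.~\eqref{E1}, $\sum_I\|e^{Z_I/2}\hat\eta\|^2=\|e^{G/2}\eta\|^2$. Hence $\iota:e^{G/2}\eta\mapsto(e^{Z_I/2}\hat\eta)_I$ extends to an isometry. Let $Z=\bigoplus_IZ_I$. Eq.~\eqref{supp} gives $\|\one(Z>b)\iota\psi\|\leq\|\one(G>b)\psi\|$. The same integration yields $\|e^{(\alpha-1/2)Z}\iota\psi\|\leq\|e^{(\alpha-1/2)G}\psi\|$, which is Eq.~\eqref{E3}. \QED

\noindent{\bf A.2 Proof of Lemma 1:} Drop the index of $\Theta_I$. For $|{\rm Im}\,p_j|\leq d$ we have
\begin{equation}\label{lip}
|\partial_j\Theta|\leq CL,\qquad\sum_{i,j}|\partial_i\partial_j\Theta|\leq CL^2 .
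\end{equation}
We may take $e^{-i\vartheta}\chi$ to be a finite sum of Gaussians, since such vectors form a core. Then
\begin{equation}\label{expZ}
(e^{\alpha Z_I}\chi)(p)=\exp\Big(\int_0^\alpha\Theta(p+ise_I)\,ds\Big)\,\chi(p+i\alpha e_I).
\end{equation}
As $\Theta$ is real on $\R^N$, the real part of the exponent is $\alpha\Theta(p)+O(|\alpha|^3L^2)$.

In the definition of $W\chi$, move the contour by $i\alpha e_I$. Then use Plancherel's theorem in $y$ and the identity $|\gamma_\sigma(s+i\alpha)|=\gamma_\sigma(s)e^{\alpha^2/4\sigma^2}$. With $\xi$ a standard Gaussian vector, the result is
\[
\|e^{\alpha z_I}W\chi\|^2=e^{\alpha^2L|I|/2}\int|\chi(k+i\alpha e_I)|^2\;\E\,e^{2\alpha\Theta(k+\xi/\sqrt L)}\,dk .
\]
By Eq.~\eqref{lip}, $\xi\mapsto\Theta(k+\xi/\sqrt L)$ has Lipschitz constant at most $CL$, and its mean is $\Theta(k)+O(L)$. Gaussian concentration bounds the expectation by $\exp(2\alpha\Theta(k)+C|\alpha|L+C\alpha^2L^2)$. Together with Eq.~\eqref{expZ} this proves the first inequality.

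For the second we use Eq.~\eqref{kick}. Conjugating $Z_I$ by $e^{is'\cdot P}e^{is\cdot Y}$ translates the argument of $\Theta$ by $\pm s$ and adds $\pm s_I'$. On the strip this changes $\Theta$ by at most $CS$, where $S=\sum_j(L|s_j|+|s_j'|)$. By Eq.~\eqref{expZ},
\[
\|e^{\alpha Z_I}E\chi\|^2\leq\E\,e^{C|\alpha|S}\;\|e^{\alpha Z_I}\chi\|^2 .
\]
For $|\alpha|=\alpha_0$ the expectation is at most $C^N$. By Jensen's inequality it is at most $C^{N|\alpha|/\alpha_0}$ for smaller $|\alpha|$. \QED

\section{Conserved densities}

Fix $u\in\R$ and put $w=iu+g/2$. Let
\[
\Delta(w)=\prod_{j\geq1}(w-T_j),\qquad\Delta'(w)=\prod_{j\geq2}(w-T_j),\qquad\cT=\prod_j\frac{w-g-iP_j}{w-iP_j}.
\]
The operator $\cT$ is unitary and conserved, and $\cT\Delta(w)=\Delta(w-g)$. Up to a phase, $\cT^k=U_v$ with $v=-k\kappa_u/L$. For symmetric $\eta\in C_c^\infty$ define $R_u\Delta(w)\eta=\Delta'(w)\eta$. Thus $R_u$ is the resolvent $(w-T_1)^{-1}$, applied to symmetric functions.

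\St{Proposition 2}{The operator $R_u$ extends to a bounded operator from $\cH_N$ to $L^2(\R^N,\delta\,dx)$. The operators $q_u[f]=gN\,R_u^*f(x_1)R_u$ satisfy
\begin{equation}\label{disp}
q_u[1]=\sum_j\kappa_u(P_j),\qquad q_u[h']=\sum_jh(x_j)-\cT^*\sum_jh(x_j)\,\cT
\end{equation}
for smooth $h$ with bounded derivative. The second identity holds on the dense subspace $\Delta(w)C_c^\infty$ of $\cH_N$, in the sense of forms. Moreover $Q_u(a):=q_u[(1+e^{La-x})^{-1}]$ satisfies
\begin{equation}\label{mono}
\cT^*Q_u(a)\,\cT\leq Q_u(a).
\end{equation}}

So $f\mapsto q_u[f]$ is a positive density for the charge $\sum\kappa_u(P_j)$, and $Q_u(a)$ is the amount of this charge to the right of $La$. The density is the particle displacement under $\cT$, just as the momentum density is the particle current under $H$. Eq.~\eqref{mono} is an exact convexity property of this displacement. It takes the place of a local equilibrium assumption.

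\subsection*{Appendix B. Proof of Proposition 2}

\noindent{\bf B.1 Density:} For ${\rm Re}\,w'\neq0$ let $\epsilon=\sgn{\rm Re}\,w'$ and
\[
m_R(p)=\prod_j\frac{1-e^{-\epsilon R(w'-ip_j)}}{w'-ip_j}.
\]
By (F3), $m_R$ preserves $C_c^\infty$, and $\Delta(w')m_R\to1$ in norm as $R\to\infty$. Hence any product of factors $\Delta(w)$ and $\Delta(w-g)$ has dense range on $C_c^\infty$, both in $\cH_N$ and in the full space.

For $w'=w-g$ we have $\epsilon=-1$, and $\Delta(w')m_R\eta$ is supported in $K_\eta+[0,R]^N$. On this set $e^{-x_1}$ is bounded uniformly in $R$. Thus $\Delta(w-g)C_c^\infty$ is also a form core for $e^{-x_1}$.

\medskip\noindent{\bf B.2 The identities \eqref{disp}:} Let $\Pi$ be the symmetriser. We first prove a resolvent identity of the kind used in \cite{NS}: for symmetric $\eta$,
\begin{equation}\label{res}
\Delta(w)\eta-gN\,\Pi\Delta'(w)\eta=\Delta(w-g)\eta .
\end{equation}
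Regard $r_j=(w-T_j)^{-1}$ as a formal series in $1/w$. The Hecke relation gives $s_jr_j=r_{j+1}(s_j-gr_j)$. By induction,
\[
s_{j-1}\cdots s_1r_1\eta=r_j\prod_{k<j}(1-gr_k)\eta .
\]
The left sides add up to $N\Pi r_1\eta$. The right sides telescope, so that $(1-gN\Pi r_1)\eta=\prod_j(1-gr_j)\eta$. Multiplying by $\Delta(w)$ gives Eq.~\eqref{res}.

Put $\psi=\Delta(w)\eta$ and $\Xi=\Delta'(w)\eta$. The function $\Xi$ is symmetric in $x_2,\dots,x_N$, so $\sum_{k>1}s_{1k}\Xi=(N\Pi-1)\Xi$. Therefore
\[
\psi=(iu-D_1+\tfrac12gN\Pi)\,\Xi,\qquad\cT\psi=\psi-gN\Pi\Xi .
\]
Let $\mathbf h=\sum h(x_j)$. It commutes with $\Pi$, and $[D_1,\mathbf h]=h'(x_1)$. Hence
\[
2\,{\rm Re}\langle\Xi,\mathbf h\psi\rangle=\langle\Xi,h'(x_1)\Xi\rangle+gN\langle\Pi\Xi,\mathbf h\,\Pi\Xi\rangle .
\]
Expanding $\langle\cT\psi,\mathbf h\cT\psi\rangle$ now gives
\[
\langle\psi,\mathbf h\psi\rangle-\langle\cT\psi,\mathbf h\cT\psi\rangle=gN\langle\Xi,h'(x_1)\Xi\rangle .
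\]
For $h(x)=x$ we have $\mathbf h=\sum Y_j$, and the left side is $\langle\psi,\sum\kappa_u(P_j)\psi\rangle$. This proves Eq.~\eqref{disp} and the boundedness of $R_u$.

\medskip\noindent{\bf B.3 The inequality \eqref{mono}:} Cherednik operators can be defined for any ordering of the indices, and $T_j^*$ is minus the operator for the reversed ordering. Let $T_j'$ belong to the ordering $2,\dots,N,1$. The relation $e^x(1-\coth\frac x2)=-1-\coth\frac x2$ gives
\[
e^{-x_1}T_je^{x_1}=T_j'+\delta_{j1}.
\]
Neither $T_1'$ nor a symmetric polynomial in $T_2',\dots,T_N'$ depends on the order of $2,\dots,N$. Consider the scalar product with the additional weight $e^{-x_1}$, and denote its norm by $\|\cdot\|_1$. It follows that $T_1-\frac12$ is skew-symmetric for this product, and that the formal adjoint of $\Delta'(w)$ is $\pm\Delta'(w-g)$. Since all these operators commute, every $\eta\in C_c^\infty(\R^N)$ satisfies
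\begin{align*}
\|\Delta'(w)\eta\|_1&=\|\Delta'(w-g)\eta\|_1,\\
\|(w-g-T_1)\eta\|_1^2-\|(w-T_1)\eta\|_1^2&=\tfrac14\big[(g+1)^2-(g-1)^2\big]\|\eta\|_1^2\geq0 .
\end{align*}
Thus $\|\Delta(w)\eta\|_1\leq\|\Delta(w-g)\eta\|_1$. By B.1, this means that $\cT e^{-x_1}\cT^*\leq e^{-x_1}$ as closed forms on the full space.

The function $s\mapsto(1+e^{La}s)^{-1}$ is operator monotone decreasing. Hence $F=(1+e^{La-x_1})^{-1}$ obeys $\cT^*F\cT\leq F$. Finally $R_u\cT=\cT R_u$, as one checks on the dense subspace $\Delta(w)^2C_c^\infty$. Eq.~\eqref{mono} follows. \QED

\section{The hydrodynamic equation}

Let $\cM$ be the space of finite positive measures on $\R^2$ with finite first moment. Convergence in $\cM$ is tested against continuous functions of at most linear growth. We call $\mu\in\cM$ {\em admissible} if $\mu=n\,dy\,dp/2\pi$ with $0\leq n\leq1$ and $\int p^2d\mu<\infty$. We write $\mu^v$ for the image of $\mu$ under $(y,p)\mapsto(y+v(p),p)$. This map preserves admissibility. For $0\leq m\leq\mu$ put
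\[
\cZ_a(m,\mu)=\int(y-a)\,dm+\frac12\langle m,\mu-m\rangle,\qquad\cF_a(\mu)=\max_m\cZ_a(m,\mu),
\]
where $\langle m,m'\rangle=\iint\varphi(p-p')\,dm\,dm'$. If $m_I$ is the part of $\mu_L^v$ carried by the indices in $I$, then $z_I=L^2\cZ_a(m_I,\mu_L^v)$.

\St{Proposition 3}{(i) $\cF_a$ is continuous on $\cM$, and $|z_*-L^2\cF_a(\mu_L^v)|\leq CL$.

(ii) The map $(x,p)\mapsto(\Upsilon(x,p),p)$ of Eq.~\eqref{Ups} defines a bijection between admissible densities $\rho$ and admissible measures $\mu$. The unique maximiser of $\cZ_a(\cdot,\mu)$ is $\one(y>\Upsilon(a,p))\mu$, and
\begin{equation}\label{der}
\cF_a(\mu)=\iint(x-a)_+\rho\,dx\,dp,\qquad\frac d{d\tau}\cF_a(\mu^{\tau\kappa_u})\Big|_{\tau=0}=\int_a^\infty\!\!\int\kappa_u\,\rho\,dp\,dx .
\end{equation}}

A {\em weak solution} of Eq.~\eqref{GHD} consists of admissible densities $\rho_t$, continuous in $t$ as distributions, and a current $j\in L^1_{\rm loc}(dt;L^1(dx\,dp))$. The first equation is to hold in distributions, and the second almost everywhere.

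\St{Proposition 4}{For each admissible $\rho_0$ there is exactly one weak solution $\rho_t$. If $\rho_0$ corresponds to $\mu_0$, then $\rho_t$ corresponds to $\mu_t:=\mu_0^{tp}$.}

The contraction argument of \cite{HD} assumes $\|\varphi\|_1\sup n<2\pi$, which can fail for $g\geq2$. In Appendix C we avoid this condition by exchanging particles and holes.

\subsection*{Appendix C. Proofs}

Let $A$ be convolution with $\varphi/2\pi$. Its symbol is $\hat\varphi$.

\St{Lemma 2}{Let $\nu:\R\to[0,1]$ be measurable. Then $1+A\nu$ and $1+\nu A$ are invertible on $L^q(\R)$, $1\leq q\leq\infty$, with bounds depending only on $g$. The function $(1+A\nu)^{-1}1$ takes values between $1$ and $1/g$.}

\Pf The functions $e^{-|s|}$ and $\sinh(bs)/\sinh(b's)$, $0<b<b'$, are Fourier transforms of positive integrable functions. For $g<1$,
\[
-\hat\varphi(s)=e^{-g|s|/2}\,\frac{\sinh((1-g)s/2)}{\sinh(s/2)} .
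\]
So $-A$ has a positive kernel of mass $1-g$, and the Neumann series gives all the claims. For $g>1$ the operator $B=A(1+A)^{-1}$ has symbol
\[
e^{-|s|/2}\,\frac{\sinh((g-1)s/2)}{\sinh(gs/2)} ,
\]
so it has a positive kernel of mass $1-1/g$. Now use $(1+A)^{-1}=1-B$ and the Neumann series in
\[
1+A\nu=(1+A)\big(1-B(1-\nu)\big),\qquad1+\nu A=\big(1-(1-\nu)B\big)(1+A).
\]
For $g=1$ we have $A=0$. \QED

\noindent{\bf C.1 Proof of Proposition 3:} If $\mu_k\to\mu$ and $m_k\leq\mu_k$, then a subsequence of the $m_k$ converges to some $m\leq\mu$, and $\cZ_a$ converges along it. This gives existence of maximisers and upper semicontinuity of $\cF_a$. Lower semicontinuity follows by approximating $dm/d\mu$ by a continuous function.

For an empirical measure, $\cZ_a$ is affine in each of the weights of $m$, apart from diagonal terms of total size $O(N/L^2)$. Up to this error the maximum is attained at some $m_I$. This proves (i).

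Let $\mu$ be admissible and let $m$ maximise $\cZ_x(\cdot,\mu)$. The first variation at $m$ is $y-\Upsilon(x,p)$, where $\Upsilon=x+\varphi*(m-\frac12\mu)$ and $\varphi*$ acts on the $p$-marginal. Since $\mu$ gives no mass to a graph, $m=\one(y>\Upsilon)\mu$. Therefore
\begin{equation}\label{fix}
\Upsilon(x,\cdot)=x-\tfrac12\varphi*\mu+A\int_{\Upsilon(x,\cdot)}^\infty n(y,\cdot)\,dy .
\end{equation}
Let $\Upsilon,\Upsilon'$ be bounded solutions for the parameters $x,x'$. Subtracting the equations gives $(1+A\nu)(\Upsilon-\Upsilon')=x-x'$, where $\nu(p)$ is the average of $n(\cdot,p)$ between $\Upsilon$ and $\Upsilon'$. By Lemma 2 the solution is unique, and so is the maximiser. Also $\Upsilon$ is increasing and bi-Lipschitz in $x$.

Define $2\pi\rho=n(\Upsilon,p)\,\partial_x\Upsilon$. Then $\mu$ is the image of $\rho$, and Eq.~\eqref{fix} becomes Eq.~\eqref{Ups}. Thus $\partial_x\Upsilon=1-\varphi*\rho$ and $\rho$ is admissible.

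Conversely, let $\rho$ be admissible. Put $\sigma=1-\varphi*\rho$ and write $2\pi\rho=\nu\sigma$ with $0\leq\nu\leq1$. Then $(1+A\nu)\sigma=1$, so $\sigma$ lies between $1$ and $1/g$. The function \eqref{Ups} is therefore increasing and bi-Lipschitz in $x$. It maps $\rho$ to an admissible measure and solves Eq.~\eqref{fix} for that measure. This gives the bijection.

Finally, $\cF_a(\mu^{\tau\kappa_u})=\max_m[\cZ_a(m,\mu)+\tau\int\kappa_udm]$. By compactness, and uniqueness of the maximiser, the derivative at $\tau=0$ is $\int\kappa_udm$, evaluated at that maximiser. In the same way $\partial_a\cF_a=-\int_a^\infty\!\int\rho$. Since $\cF_a\to0$ as $a\to\infty$, Eq.~\eqref{der} follows. \QED

\noindent{\bf C.2 Proof of Proposition 4:} For any family $\rho_t$ write $h_t=\int_x^\infty\rho_t\,dx'$.

{\em Existence.} Let $\rho_t$ correspond to $\mu_t$, and put $M(y,p)=\frac1{2\pi}\int_y^\infty n_0(y',p)\,dy'$. Then
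\begin{equation}\label{height}
h_t=M(\Upsilon_t-tp,p),\qquad\Upsilon_t=x+\varphi*h_t-\tfrac12\varphi*\mu_0 .
\end{equation}
For a suitable $\nu$ with values in $[0,1]$ this gives
\[
(1+\nu A)(h_t-h_s)=M(\Upsilon_s-tp,p)-M(\Upsilon_s-sp,p).
\]
Use Lemma 2 and change variables from $x$ to $\Upsilon_s$. For $q=1,2$ we obtain
\[
\|h_t-h_s\|_{L^q(dx\,dp)}\leq C|t-s|\,\|pn_0\|_{L^q}<\infty .
\]
So $j=\partial_th$ exists in $L^\infty(dt;L^1\cap L^2)$, and the continuity equation holds. For almost every $p$, the function $\Upsilon_t-tp$ lies in $W^{1,1}_{\rm loc}(dt\,dx)$, with gradient $(\varphi*j-p,\,1-\varphi*\rho)$. By Eq.~\eqref{height}, $h$ is a Lipschitz function of it. Hence this gradient is parallel to $(j,-\rho)$, which is the second equation in \eqref{GHD}.

{\em Uniqueness.} For a weak solution, $\partial_th=j$ and $\int\rho_t\,dx$ is constant in time. So $\Upsilon_t-tp$ has the same gradient as above. For $f\in C_c^\infty(\R^2)$ put $F=f(\Upsilon_t-tp,p)$. Then
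\[
\partial_t(F\rho)+\partial_x(Fj)=(\partial_yf)\,\big[\rho(\varphi*j-p)+j(1-\varphi*\rho)\big]=0 .
\]
The product rule is justified by mollifying $F$, because $\rho$ and $\partial_xF$ are bounded while $j$ and $\partial_tF$ are locally integrable. Integrating over $x$ and $p$ shows that the measure corresponding to $\rho_t$ is $\mu_*^{tp}$ for a fixed $\mu_*$ and almost all $t$. By continuity, $\rho_t$ is the solution constructed above from $\mu_*$, and $\mu_*=\mu_0$. \QED

\section{The hydrodynamic limit and its fluctuations}

\subsection{The law of large numbers}

\St{Theorem 2}{Let $g>0$, and let $\psi_L$ be states with
\begin{equation}\label{tight}
\sup_LL^{-1}\langle H\rangle<\infty,\qquad\lim_{R\to\infty}\limsup_{L\to\infty}L^{-2}\Big\langle\sum_j(|x_j|-RL)_+\Big\rangle=0 .
\end{equation}
Suppose that, for all $u$ and $a$, the observable $L^{-1}Q_u(a)$ converges in probability to a constant. Then there is a unique admissible $\rho_0$ for which these constants are $\int_a^\infty\!\int\kappa_u\rho_0$. Let $\rho_t$ be the weak solution of Eq.~\eqref{GHD} with this initial value. For every $t\in\R$, in the states $e^{-iLtH}\psi_L$,
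\[
\frac1LQ_u(a)\to\int_a^\infty\!\!\int\kappa_u\,\rho_t\,dp\,dx,\qquad\frac1L\sum_jf(x_j/L)\to\iint f(x)\,\rho_t\,dx\,dp
\]
in probability, for all $u$, $a$ and $f\in C_c(\R)$.}

\Pf We first show that the laws of $\mu_L$ are tight in $\cM$. The energy bound controls $\E\int p^2d\mu_L$. For $v=0$ we have $z_*\geq\sum_j(y_j-La-CL)_+$. By Eq.~\eqref{norm},
\[
\E\int(y-a-C)_+\,d\mu_L\leq L^{-2}\Big\langle\sum_j(x_j-La)_+\Big\rangle+CL^{-1/2}.
\]
The reflection $x\to-x$ acts on the sample by $(y,p)\to(-y,-p)$ and gives the corresponding bound on the left. Tightness now follows from Eq.~\eqref{tight}. Pass to a subsequence along which $\mu_L$ converges in law to a random measure $\mu$.

This limit is admissible almost surely, by a semiclassical Pauli principle (compare \cite{FLS}). Indeed, let $N_S$ be the number of points $(y_j/L,p_j)$ in a rectangle $S$, and let $B=V_1^*\one_SV_1$. By Eq.~\eqref{kick}, $\tr B=L|S|/2\pi$. Antisymmetry gives, for $s>0$,
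\[
\E\,e^{sN_S}=\big\langle\hat\psi,(1+(e^s-1)B)^{\otimes N}\hat\psi\big\rangle\leq\exp\big((e^s-1)\tr B\big).
\]
Hence $\mu(S)\leq|S|/2\pi$ almost surely for all open rational rectangles.

Fix $t,u,a$. Let $v=tp$ and $Q=L^{-1}U_v^*Q_u(a)U_v$. For $\eps>0$ put $k=\lceil\eps L\rceil$ and $\tau=k/L$, and define
\[
Q_-=\frac1k\sum_{l=0}^{k-1}\cT^{-l}Q\,\cT^l,\qquad Q_+=\frac1k\sum_{l=1}^k\cT^lQ\,\cT^{-l}.
\]
By Proposition 2, $0\leq Q_-\leq Q\leq Q_+\leq C$. The sums telescope by Eq.~\eqref{disp}, so that
\[
Q_\pm=\pm\frac{G_a^{v\pm\tau\kappa_u}-G_a^v}{\tau L^2}
\]
on the dense subspace $U_v^*\Delta(w)^{k+1}\Delta(w-g)^{k+1}C_c^\infty$. Theorem 1 and Proposition 3(i) give
\[
\|VQ_\pm-\Psi_\pm(\mu_L)V\|\leq\frac C{\eps\sqrt L},\qquad\Psi_\pm(\mu)=\pm\frac{\cF_a(\mu^{v\pm\tau\kappa_u})-\cF_a(\mu^v)}\tau .
\]
The functions $\Psi_\pm$ are continuous, and bounded on measures of mass at most $\Lambda$. By Eq.~\eqref{der}, at admissible $\mu$ both tend to $\Psi(\mu)=\int_a^\infty\!\int\kappa_u\rho_t$ as $\tau\to0$, where $\rho_t$ corresponds to $\mu^v$. Also
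\[
\|(Q-Q_-)\psi_L\|^2\leq C\langle\psi_L,(Q_+-Q_-)\psi_L\rangle .
\]
Letting $L\to\infty$ and then $\eps\to0$, we conclude that for every constant $c$
\begin{equation}\label{key}
\lim_{L\to\infty}\|(Q-c)\psi_L\|^2=\E\,|\Psi(\mu)-c|^2 .
\end{equation}

Take $t=0$. By hypothesis, the quantities $\int_a^\infty\!\int\kappa_u\rho_0$ equal the given constants almost surely for all rational $u,a$. They are continuous in $u$ and $a$. They determine $\rho_0$, because the Fourier transform of $\kappa_0$ has no zeros. Hence $\mu$ is deterministic and does not depend on the subsequence. Eq.~\eqref{key} and Proposition 4 now give the first limit.

For the second, apply Eq.~\eqref{norm} and Proposition 3 to $L^{-2}(G_a^v-G_{a'}^v)$. This gives the claim for $f(x)=(x-a)_+-(x-a')_+$, since $\log(1+e^s)-s_+$ is bounded. Every $f\in C_c(\R)$ is a uniform limit of linear combinations of such functions. \QED

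\subsection{Fluctuations}

Observables at different times do not commute. We say that the $X_{t,a}$ {\em converge jointly} to random variables $\xi_{t,a}$ if
\[
\big\langle\psi_L,f_1(X_{t_1,a_1})\cdots f_k(X_{t_k,a_k})\psi_L\big\rangle\to\E\prod_if_i(\xi_{t_i,a_i})
\]
for all $k$, all $(t_i,a_i)$ and all $f_i\in C_c^\infty(\R)$. The limit does not depend on the order of the factors.

\St{Theorem 3}{Let $g\geq1$. Let $\mu_0$ be admissible with compact support, and let $\rho_t$ be the corresponding solution of Eq.~\eqref{GHD}. Suppose that the samples of the states $\psi_L$ satisfy
\begin{equation}\label{var}
\sup_{|b|\leq1}\ \E\,\Big|\int b\,d(\mu_L-\mu_0)\Big|^2=O(1/L),
\end{equation}
the supremum being over Borel functions. Suppose also that the random variables $\sqrt L\int\zeta_{t,a}\,d(\mu_L-\mu_0)$ converge in finite-dimensional distributions to $\xi_{t,a}$. Then the operators $X_{t,a}$ of Eq.~\eqref{X} converge jointly to $\xi_{t,a}$.}

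As the proof shows, $\zeta_{t,a}$ is the first variation of $\iint(x-a)_+\rho_t$ with respect to $\mu_0$. Thus the limit is obtained by propagating the initial noise with the linearisation of Eq.~\eqref{GHD}.

\medskip\Pf Fix $t,a$. Put $v=tp$, $\alpha=dL^{-2/3}$ and $c_L=L^2\cF_a(\mu_t)$. Let
\[
\xi_L=\sqrt L\int\zeta_{t,a}\,d(\mu_L-\mu_0).
\]
We write $O_P$ for bounds in probability, with constants that may depend on the data.

{\em Step 1: the classical expansion.} Let $\beta(y,p)=y-\Upsilon_t(a,p)$, and let $\bar m=\one(\beta>0)\mu_t$ be the maximiser for $\mu_t$. For $m\leq\mu_L^v$ put $\delta_1=m-\bar m$ and $\delta_2=\mu_L^v-\mu_t-\delta_1$. Since $\beta=y-a+\frac12\varphi*(\mu_t-2\bar m)$, expanding the bilinear term gives the exact identity
\begin{equation}\label{expand}
\cZ_a(m,\mu_L^v)=\cF_a(\mu_t)+\frac{\xi_L}{\sqrt L}+\Big[\int\beta\,dm-\int\beta_+\,d\mu_L^v\Big]+\frac12\langle\delta_1,\delta_2\rangle .
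\end{equation}
For $g\geq1$ we have $\hat\varphi\geq0$, and $\langle\delta_1,\delta_1\rangle=\int\hat\varphi(s)\,|\int e^{isp}d\delta_1|^2ds$. So the form $\langle\cdot,\cdot\rangle$ is positive, and
\[
\langle\delta_1,\delta_2\rangle\leq\tfrac14\langle\mu_L-\mu_0,\mu_L-\mu_0\rangle=O_P(1/L)
\]
by Eq.~\eqref{var}, uniformly in $m$.

Let $\beta_j=\beta(y_j/L+tp_j,p_j)$. For $m=m_I$ the bracket in Eq.~\eqref{expand} is $-L^{-1}\sum|\beta_j|$, summed over the indices at which $I$ differs from $\{j:\beta_j>0\}$. Summing $e^{2\alpha z_I}$ over $I$ therefore gives
\[
z_{(\alpha)}\leq c_L+L^{3/2}\xi_L+O_P(L)+\frac1{2\alpha}\sum_j\log\big(1+e^{-2\alpha L|\beta_j|}\big).
\]
We have $\mu_t(|\beta|\leq s)=O(s)$, because $\mu_t$ has bounded density and compact support. With Eq.~\eqref{var} this shows that the last term is $O_P(\alpha^{-2})=O_P(L^{4/3})$.

Define $\beta_j'$ in the same way from the coarse outcomes, and take the marking $J=\{j:\beta_j'>0\}$. Put $\eps_L=L^{-3/10}$. The function $\beta$ is Lipschitz. By Section 3.3, $|\beta_j-\beta_j'|\leq\eps_L$ for all $j$ with probability tending to one. On this event $m_J$ differs from $\one(\beta>0)\mu_L^v$ only at points with $|\beta_j|\leq\eps_L$. These points have total mass $O_P(\eps_L)$. Hence, for $m=m_J$, the bracket in Eq.~\eqref{expand} is $O_P(\eps_L^2)$. By Eq.~\eqref{var}, so are $\langle\delta_1,\delta_1\rangle$ and $\langle\delta_2,\delta_2\rangle$. Thus $z_J=c_L+L^{3/2}\xi_L+O_P(L^{7/5})$.

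Put $\xi^+=L^{-3/2}(z_{(\alpha)}-c_L)$ and $\xi^-=L^{-3/2}(z_J-c_L)$. Since $z_J\leq z_{(\alpha)}$, we have shown that
\begin{equation}\label{squeeze}
\xi^\pm-\xi_L\to0\quad\text{in measure with respect to }|V\psi_L|^2 .
\end{equation}

{\em Step 2: passage to operators.} Put $X=L^{-3/2}(G_a^v-c_L)$. By Eq.~\eqref{der}, $X$ differs from $X_{t,a}$ by a commuting operator of norm $O(L^{-1/2})$, so we may work with $X$. We claim that Eq.~\eqref{squeeze} implies
\begin{equation}\label{inter}
\|Vf(X)\psi_L-f(\xi_L)V\psi_L\|\to0\qquad(f\in C_c^\infty)
\end{equation}
for any bounded sequence of vectors $\psi_L$.

Let $\Pi_b=\one(X>b)$ and $\pi_b=\one(\xi_L>b)$, and fix $\eps>0$. By Eq.~\eqref{sharp}, the operators
\[
\one(\xi^+\leq b-\eps)\,V\,\Pi_b\qquad\text{and}\qquad\one(\xi^-\geq b+\eps)\,V(1-\Pi_b)
\]
have norm at most $M_\alpha e^{-\alpha\eps L^{3/2}}=\exp(CL^{2/3}-d\eps L^{5/6})$. This tends to zero uniformly in $b$. Since $V$ is an isometry,
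\[
\|V\Pi_b\psi-\pi_bV\psi\|^2={\rm Re}\,\langle V\Pi_b\psi,(1-\pi_b)V\psi\rangle+{\rm Re}\,\langle V(1-\Pi_b)\psi,\pi_bV\psi\rangle .
\]
Outside the sets $\{|\xi_L-b|\leq2\eps\}$ and $\{|\xi^\pm-\xi_L|>\eps\}$, the condition $\xi_L\leq b$ implies $\xi^+\leq b-\eps$. Likewise $\xi_L>b$ implies $\xi^-\geq b+\eps$. For $\psi=\psi_L$, the right side is therefore at most a constant times
\[
\|\one(|\xi_L-b|\leq2\eps)V\psi_L\|+o(1),
\]
uniformly in $b$. The square of this norm has integral $O(\eps)$ over $b$. Now write $f(X)=\int f'(b)\Pi_b\,db$ and use H\"older's inequality. This bounds the upper limit in Eq.~\eqref{inter} by $O(\eps^{1/4})$, which proves the claim.

By Eq.~\eqref{inter}, $|Vf(X)\psi_L|$ is bounded by $\sup|f|\,|V\psi_L|$, up to an error tending to zero in $L^2$. So Eq.~\eqref{squeeze}, for any other pair $(t',a')$, remains true for the vectors $f(X)\psi_L$. We can therefore apply Eq.~\eqref{inter} to one factor after another. The expectation of the operator product differs by $o(1)$ from that of the corresponding product of functions of the sample, and the theorem follows. \QED

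\subsection{Ideal gases of quasi-particles}

For a function $b$ on $\R^2$ let $\Op(b)=W_1^*\,b(y/L,p)\,W_1$. Take $n\in C_c^2(\R^2)$ with $0\leq n\leq1$, and take $\Lambda>\iint n/2\pi$. On the antisymmetric Fock space consider the gauge invariant quasi-free state with one-particle density matrix $\Op(n)$. Condition it on $N\leq\Lambda L$, and regard it as a state of the CS gas by (F1).

\St{Theorem 4}{These states satisfy the hypotheses of Theorem 2, with $\rho_0$ corresponding to $\mu_0=n\,dy\,dp/2\pi$. For $g\geq1$, the $X_{t,a}$ converge jointly to the centred Gaussian field with covariance \eqref{cov}.}

\Pf Without the conditioning, the sample is a determinantal process with kernel $K=V_1\Op(n)V_1^*$, and $\tr K=L\iint n/2\pi$. The conditioning removes an event of exponentially small probability, and so does not affect the limits below.

By Eq.~\eqref{kick}, $\E\mu_L$ is the convolution of $\mu_0$ with a centred Gaussian of variance $O(1/L)$. It differs from $\mu_0$ by $O(1/L)$ in total variation. For bounded real $b$,
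\[
{\rm Var}\sum_jb(y_j/L,p_j)=\tr Kb^2-\tr KbKb\leq\sup|b|^2\,\tr K .
\]
This gives Eq.~\eqref{var}. With probability tending to one, all sample points lie in a fixed neighbourhood of ${\rm supp}\,n$. Hence $\mu_L\to\mu_0$ in $\cM$ in probability.

The energy is $O(L)$. The second condition in Eq.~\eqref{tight} follows from Eq.~\eqref{norm}, the bound $z_*\leq\sum_j(y_j-La+CL)_+$ for $v=0$, and reflection. Eq.~\eqref{key}, whose proof used only Eq.~\eqref{tight}, then gives the remaining hypothesis of Theorem 2.

Let $b$ be bounded and Lipschitz, and equal to a given linear combination of the $\zeta_{t,a}$ on the above neighbourhood. The standard expansion of the Fredholm determinant (see e.g.\ \cite{So}) gives
\begin{align*}
\log\E\,e^{i\sqrt L\int b\,d\mu_L}&=\tr\log\big(1+K(e^{ib/\sqrt L}-1)\big)\\
&=\frac{i\tr Kb}{\sqrt L}-\frac{\tr Kb^2-\tr KbKb}{2L}+O(L^{-1/2}).
\end{align*}
Here $\tr Kb=L\int b\,d\mu_0+O(1)$ and $L^{-1}\tr Kb^2\to\int b^2d\mu_0$. By Eq.~\eqref{kick}, $V_1^*bV_1-\Op(b)\to0$ in norm. Moreover, $\Op(b)\Op(b')-\Op(bb')\to0$ in norm for bounded Lipschitz symbols. Therefore $L^{-1}\tr KbKb\to\int nb^2d\mu_0$.

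So $\sqrt L\int b\,d(\mu_L-\mu_0)$ is asymptotically centred normal with variance $\iint n(1-n)b^2/2\pi$. Theorem 3 completes the proof. \QED

\end{document}
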